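\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{nosep}
\setlist[enumerate,1]{label=\upshape(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bH}{\mathbb H}
\newcommand{\bR}{\mathbb R}
\newcommand{\HKT}{\textsc{hkt}}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\begin{center}
  \LARGE\bfseries Complete Strong HKT Four-Manifolds
\end{center}
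\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
  We classify complete strong HKT manifolds of dimension four in terms
  of hyperKähler orbifolds, with no hypothesis on symmetry, curvature
  or topology.  Completeness forces the Lee form to be closed.  Apart
  from Hopf surfaces, the metric is then $Hg_0$, where $g_0$ extends to
  a complete hyperKähler orbifold and $H$ is a constant plus the Green
  potential of a measure.  We determine exactly which measures occur;
  their supports have dimension zero, but may be Cantor sets.  It
  follows that every complete example with one end is hyperKähler.
  The result also applies to complete pluriclosed surfaces with
  vanishing Bismut--Ricci form.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Strong \HKT\ geometry is the version of hyperKähler geometry in which
the Levi-Civita connection is replaced by a metric connection whose
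torsion is a closed three-form.  It occurs on the target spaces of
supersymmetric sigma models, and in dimension four there are many local
examples.  Callan, Harvey and Strominger~\cite{CHS} obtained such
metrics by multiplying a hyperKähler metric by a positive harmonic
function.  T-duality applied to Gibbons--Hawking metrics is a second
source~\cite{GPS}.  Chave, Tod and Valent~\cite{CTV} found examples
that are not even locally conformal to hyperKähler metrics.

Completeness is a much more restrictive matter.  Swann~\cite{Swann}
pointed out that most of the known metrics are incomplete, and used the
twist construction to produce complete ones.  In the same paper,
extending work of Bielawski~\cite{Bielawski}, he classified complete
hyperKähler four-manifolds with a tri-Hamiltonian circle action: they
are given by potentials $c+\frac12\sum\|p-p_i\|^{-1}$ on~$\bR^3$.  For
strong \HKT\ four-manifolds the compact case is settled by
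Boyer~\cite{Boyer} and Gauduchon and Ivanov~\cite{GI}; the only
examples with torsion are Hopf surfaces.  Streets and
Ustinovskiy~\cite{SU} have classification results for the related
generalised Kähler--Ricci solitons, assuming a circle symmetry.

In this paper we treat all complete strong \HKT\ four-manifolds.  The
result, Theorem~\ref{thm:main}, is that each is either a Hopf surface
or has the form
\[
  \Bigl(N\setminus\supp\nu,\ \
  \Bigl(c+\int_NG(\cdot,y)\,d\nu(y)\Bigr)g_0\Bigr),
\]
where $(N,g_0)$ is a complete hyperKähler orbifold with Green's
function~$G$, and $\nu$ is a measure satisfying an explicit divergence
condition.  This is a counterpart of Swann's theorem that needs no
symmetry, with $N$ in the role of~$\bR^3$.  It reduces the subject to
the torsion-free case; we do not classify the orbifolds $N$ themselves.

We collect the local identities in \S\ref{sec:identities} and state
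the classification in \S\ref{sec:statement}.  The first half of the
proof, in \S\ref{sec:lee}, shows that the Lee form is closed.  On a
compact manifold this is an application of Stokes' Theorem.  Here
nothing is known about the growth of the Lee form or of the volume, so
we first change the conformal gauge by a Green potential.  A duality
argument and a refined Kato inequality then give an estimate that is
just strong enough for Stokes' Theorem to apply.  In the Ricci-flat
case it has the form of Colding's gradient estimate for the Green's
function~\cite{Colding}.  In physical terms, the conclusion is that a
dilaton exists.  Papadopoulos and Witten~\cite{PW} showed that scale
invariant sigma models with compact target have one, gave
counterexamples with extended supersymmetry on other targets, and
suggested that some completeness condition should suffice.  For strong
\HKT\ targets of dimension four, metric completeness is enough.

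The second half concerns an incomplete hyperKähler metric that becomes
complete after multiplication by a harmonic function.  The model is the
theorem of Schoen and Yau~\cite{SY} on conformally flat manifolds,
which underlies \cite{Bielawski,Swann}.  We have no developing map, so
the ambient space has to be constructed.  In \S\ref{sec:completion} we
show that the metric completion has non-negative Ricci curvature in the
synthetic sense.  In \S\ref{sec:removal} we show that it is a smooth
orbifold, using a heat kernel identity that is special to hyperKähler
four-manifolds.  The conformal factor is identified in
\S\ref{sec:factor}, and \S\ref{sec:consequences} gives applications to
Hermitian surfaces and to circle actions.

\section{Fundamental identities}
\label{sec:identities}

Let $(M,g,I,J,K)$ be a connected almost hyperHermitian four-manifold.
Put $\omega_A=g(A\cdot,\cdot)$ for $A=I,J,K$, and orient $M$ so that
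these forms are self-dual.  We identify vector fields with one-forms,
and take $\Delta=\dv\nabla$.

The structure is \emph{strong \HKT} if
$Id\omega_I=Jd\omega_J=Kd\omega_K$ and this three-form is closed.  In
dimension four we have $d\omega_A=\theta_A\wedge\omega_A$ for unique
one-forms~$\theta_A$, and $Ad\omega_A=\pm{*\theta_A}$ with a universal
sign.  So the conditions are
\begin{equation}
  \label{eq:shkt}
  d\omega_A=\theta\wedge\omega_A\quad(A=I,J,K),\qquad \dv\theta=0,
\end{equation}
for a single one-form~$\theta$, the \emph{Lee form}.  We assume
\eqref{eq:shkt} from now on.  Differentiating shows that $F=d\theta$ is
anti-self-dual.  The structures $I,J,K$ are parallel for the Obata
connection
\[
  D_XY=\nabla_XY-\tfrac12\bigl(\theta(X)Y+\theta(Y)X-g(X,Y)\theta\bigr),
\]
and the Ricci tensor of $D$ has no symmetric part,
see~\cite{PS,GT}.  As $\dv\theta=0$, this says
\begin{equation}
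  \label{eq:ricci}
  \Ric+\sym\nabla\theta
  =\tfrac12\bigl(|\theta|^2g-\theta\otimes\theta\bigr).
\end{equation}

We will use the operators
\[
  L=\Delta-\nabla_\theta,\qquad L^*=\Delta+\nabla_\theta .
\]
They are formal adjoints and both annihilate constants.  For $u>0$, the
metric $ug$ has Lee form $\theta+d\log u$, and the $ug$-divergence of
this form is $u^{-2}L^*u$.  Thus $ug$ is strong \HKT\ exactly when
$L^*u=0$, and its operator $L^*$ is then
$\phi\mapsto u^{-2}L^*(u\phi)$.  In the same way, if $\theta=d\log H$
then $g_0=g/H$ is hyperKähler and $H$ is $g_0$-harmonic.  Conversely,
such a pair $(g_0,H)$ gives a strong \HKT\ metric~$Hg_0$.

\begin{lemma}
  \label{lem:kato}
  We have $L^*|\theta|^2=2|\nabla\theta|^2$.  If $u>0$ and $L^*u=0$ on
  an open set, then $|du+u\theta|^{2/3}$ is $L^*$-subharmonic there.
\end{lemma}

\begin{proof}
  As $F$ is closed and anti-self-dual, $d^*d\theta=0$.  So $\theta$ is
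  harmonic, and the Bochner formula with \eqref{eq:ricci} gives
  \[
    \tfrac12\Delta|\theta|^2=|\nabla\theta|^2+\Ric(\theta,\theta)
    =|\nabla\theta|^2-\tfrac12\nabla_\theta|\theta|^2 .
  \]
  Given a unit vector $e$, write $\nabla_{Be}\theta=q_Be$ with
  $q_B\in\bH$, for $B=1,I,J,K$.  The vanishing of $\dv\theta$ and $F^+$
  says $\sum_Bq_B\overline B=0$, so
  $|q_1|^2\leqslant3\sum_{B\ne1}|q_B|^2$.  Taking $e$ along
  $\nabla|\theta|$, we get
  $|\nabla\theta|^2\geqslant\frac43|\nabla|\theta||^2$.  It follows that
  $L^*(|\theta|^2+\delta)^{1/3}\geqslant0$ for each $\delta>0$, which
  proves the case $u=1$.  In general apply this to $ug$, for which the
  function $|\theta|^{2/3}$ becomes $|du+u\theta|^{2/3}/u$.
\end{proof}

For a vector field $\beta$, put $\dv_\theta\beta=\dv\beta-\theta(\beta)$
and
\[
  \square\beta=\sum_{A=1,I,J,K}A\,\nabla\dv_\theta(A^{-1}\beta).
\]
The Bismut connection is $\hat\nabla_X=\nabla_X-\frac12T_X$, where
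$g(T_XY,Z)=\vol(\theta,X,Y,Z)$.  It is metric.  It differs from $D_X$
by a scalar and an anti-self-dual endomorphism, so it preserves
$I,J,K$.

\begin{lemma}
  \label{lem:weitzenbock}
  For any function $h$ we have $\dv_\theta\nabla h=Lh$, and
  $\dv_\theta(A\nabla h)=0$ for $A=I,J,K$.  Moreover
  \begin{equation}
    \label{eq:box}
    \square\beta=\tr\hat\nabla^2\beta-\hat\nabla_\theta\beta
    +F(\beta,\cdot).
  \end{equation}
  In particular, $\square\beta=\lambda\beta-\beta_0$ implies
  $(\lambda-L)|\beta|\leqslant|\beta_0|$ weakly.
\end{lemma}

\begin{proof}
  The contraction of $A\nabla h$ with the volume form is
  $-dh\wedge\omega_A$.  Differentiating and using \eqref{eq:shkt} gives
  $\dv(A\nabla h)=\theta(A\nabla h)$.  Hence
  $\square\nabla h=\nabla Lh$.

  Both sides of \eqref{eq:box} commute with $I,J,K$ and have the symbol
  of the Laplacian, so their difference has order one.  The fields
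  $A\nabla h$, for $A=1,I,J,K$, span all one-jets at a point.  It is
  therefore enough to check \eqref{eq:box} for $\beta=\nabla h$.  In an
  orthonormal frame
  \[
    \tr\hat\nabla^2\beta=\tr\nabla^2\beta-\sum_iT_i\nabla_i\beta
    -\tfrac12\sum_i(\nabla_iT)_i\beta+\tfrac14\sum_iT_iT_i\beta .
  \]
  Paired with $Z$, the four terms on the right are
  \[
    Z(\Delta h)+\Ric(\beta,Z),\quad 0,\quad -\tfrac12F(\beta,Z),\quad
    -\tfrac12\bigl(|\theta|^2g-\theta\otimes\theta\bigr)(\beta,Z),
  \]
  where the third uses $*F=-F$.  By \eqref{eq:ricci} their sum is
  $Z(\Delta h)-(\nabla_\beta\theta)(Z)$.  As
  $\hat\nabla_\theta=\nabla_\theta$, the right-hand side of
  \eqref{eq:box} paired with $Z$ is
  \[
    Z(\Delta h)-(\nabla_Z\theta)(\beta)-g(\nabla_\theta\beta,Z)=Z(Lh),
  \]
  as required.  Finally $F$ is skew, so
  $\frac12L|\beta|^2=|\hat\nabla\beta|^2+g(\square\beta,\beta)$, and the
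  last claim is Kato's inequality.
\end{proof}

\section{Complete metrics}
\label{sec:statement}

Let $(N,g_0)$ be a complete connected hyperKähler orbifold of dimension
four.  Its singular points are isolated.  If $N$ is non-parabolic, let
$G$ be the minimal positive Green's function.  The Li--Yau estimates
give $G(x,y)\geqslant C^{-1}d(x,y)^{-2}$ everywhere, and a similar
upper bound on each bounded set.  For a Radon measure~$\nu\geqslant0$,
write $G\nu=\int G(\cdot,y)\,d\nu(y)$.  If $N$ is parabolic we allow
only $\nu=0$, and put $G\nu=0$.

Call $(N,c,\nu)$, with $c\geqslant0$ constant, \emph{admissible} if
$H=c+G\nu$ is neither identically zero nor identically infinite, the
set $S=\supp\nu$ contains the singular points of~$N$, and
\begin{equation}
  \label{eq:wolff}
  \int_0^1\nu\bigl(B(p,r)\bigr)^{1/2}\,\frac{dr}r=\infty
  \qquad\text{for every }p\in S.
\end{equation}
This integral is a Wolff potential; Labutin~\cite{Labutin} uses such
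potentials in a completeness criterion for singular Yamabe metrics.
Condition \eqref{eq:wolff} forces
$\limsup_{r\to0}r^{-s}\nu(B(p,r))=\infty$ for each $s>0$.  So $S$ has
Hausdorff dimension zero and $N\setminus S$ is connected.  The metric
$Hg_0$ on $N\setminus S$ is strong \HKT.  Here are the main examples.
\begin{enumerate}
\item For $\nu=0$ we have the complete hyperKähler four-manifolds.
\item Any sum of point masses on a closed discrete set satisfies
  \eqref{eq:wolff}.  These give the five-brane metrics of~\cite{CHS},
  with a cylindrical end at each point.  For $N=\bH$, $c=0$ and one
  mass, the result is a round cylinder $\bR\times S^3$.  Its compact
  quotients preserving the structure are the \emph{Hopf surfaces}.
\item Take a Cantor set in $\bH$ whose $k$th stage has $2^k$ pieces of
  diameter comparable to $\exp(-2^k)$, and give each piece mass
  $2^{-k}$.  Then \eqref{eq:wolff} holds.  The measure has no atoms and
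  $\bH\setminus S$ has uncountably many ends.  Nothing like this
  happens for the Gibbons--Hawking potentials of~\cite{Swann}.
\end{enumerate}

\begin{theorem}
  \label{thm:main}
  A connected strong \HKT\ four-manifold is complete if and only if it
  is a Hopf surface or is isomorphic to
  $\bigl(N\setminus\supp\nu,\ (c+G\nu)g_0\bigr)$ for an admissible
  triple $(N,c,\nu)$.
\end{theorem}

In the second case the Lee form determines $H$ up to a constant factor,
and $N$ is the metric completion of $g/H$.  So the triple is unique up
to scaling.

\begin{corollary}
  A complete strong \HKT\ four-manifold with exactly one end is
  hyperKähler.  In particular this holds for every complete strong
  \HKT\ metric on~$\bR^4$.
\end{corollary}

\begin{proof}
  Hopf surfaces are compact.  If $\nu\ne0$, then $N$ is non-compact.
  As $S$ has dimension zero, some small sphere about a point of $S$
  misses~$S$.  This sphere is compact in $N\setminus S$ and separates
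  two ends.
\end{proof}

The proof of the theorem occupies the next four sections.

\section{The Lee form}
\label{sec:lee}

\begin{theorem}
  \label{thm:closed}
  The Lee form of a complete strong \HKT\ four-manifold is closed.
\end{theorem}

Exhaust $M$ by relatively compact smooth domains~$\Omega_j$.  For
$\lambda>0$, let $R_\lambda$ and $R^*_\lambda$ be the limits of the
Dirichlet inverses of $\lambda-L$ and $\lambda-L^*$ on~$\Omega_j$.
They preserve positivity and are adjoint to each other.

The left-hand side of \eqref{eq:ricci} is the Bakry--Émery tensor
of~$L$, and the right-hand side is non-negative.  As $M$ is complete,
the $L$-diffusion does not explode and
$|\nabla e^{tL}f|\leqslant e^{tL}|\nabla f|$,
see~\cite[Chapter~2]{Wang}.  We use these facts in the following form.
\begin{enumerate}[label=(\alph*)]
\item If $\phi$ and $f$ are bounded and $(\lambda-L)\phi\leqslant f$
  weakly, then $\phi\leqslant R_\lambda f$.
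\item For $f\in C_c^\infty(M)$, the function $R_\lambda f$ has bounded
  gradient.
\end{enumerate}
We have no such control of $L^*$, so we reach it by duality.

\begin{lemma}
  \label{lem:dual}
  For $\sigma\in C_c^\infty(M)$ and $u=R_\lambda^*\sigma$, we have
  $|du+u\theta|\leqslant R_\lambda^*|d\sigma+\sigma\theta|$.
\end{lemma}

\begin{proof}
  Let $\beta_0$ be a smooth vector field with compact support.  For
  $A=1,I,J,K$, put $h_A=R_\lambda\dv_\theta(A^{-1}\beta_0)$, and set
  \[
    \beta=\lambda^{-1}\Bigl(\beta_0+\sum_AA\nabla h_A\Bigr).
  \]
  This field is bounded, by~(b).  Lemma~\ref{lem:weitzenbock} gives
  $\dv_\theta(A^{-1}\beta)=h_A$, and so
  $\square\beta=\lambda\beta-\beta_0$.  By the same lemma and~(a), we
  have $|\beta|\leqslant R_\lambda|\beta_0|$.  Now
  \begin{align*}
    \int g(du+u\theta,\beta_0)
    &=-\int u\dv_\theta\beta_0=-\int\sigma h_1
      =-\int\sigma\dv_\theta\beta
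      =\int g(d\sigma+\sigma\theta,\beta)\\
    &\leqslant\int|d\sigma+\sigma\theta|\,R_\lambda|\beta_0|
      =\int|\beta_0|\,R_\lambda^*|d\sigma+\sigma\theta| .
  \end{align*}
  As $\beta_0$ is arbitrary, the result follows.
\end{proof}

Fix $\sigma\geqslant0$ with $\int\sigma=1$, supported in the interior
of a small closed ball~$B$, and put $u_\lambda=R^*_\lambda\sigma$.  For
$x\notin B$, the kernel $R_\lambda(\cdot,x)$ is a positive solution of
$(\lambda-L)\phi=0$ on~$B$.  Harnack's inequality and
Lemma~\ref{lem:dual} therefore give
\begin{equation}
  \label{eq:first}
  |du_\lambda+u_\lambda\theta|\leqslant Cu_\lambda
  \qquad\text{on }M\setminus B,
\end{equation}
with $C$ independent of $\lambda\in(0,1]$.  As $\lambda$ decreases
to~$0$, the functions $u_\lambda$ increase, and the limit is finite
either everywhere or nowhere.

Suppose first that it is infinite.  Then $L^*$ is recurrent, so every
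$L^*$-superharmonic function that is bounded below is constant.  Fix
$x_0\notin B$.  A subsequence of $u_\lambda/u_\lambda(x_0)$ converges
locally smoothly to a positive $L^*$-harmonic function, hence to~$1$.
By \eqref{eq:first}, $\theta$ is bounded.  Lemma~\ref{lem:kato} now
shows that $|\theta|^2$ is constant and that $\nabla\theta=0$.  In
particular $d\theta=0$.

Now suppose the limit $u$ is finite.  Then $L^*u=-\sigma$, and $u$ is
the increasing limit of the Dirichlet solutions $u_j$ on~$\Omega_j$.
Put $\psi=|du+u\theta|^{2/3}$ and choose $C_1$ with
$\psi\leqslant C_1u$ on~$B$.  We claim that this inequality holds on
all of~$M$.  For $\varepsilon>0$, the function
$\psi'=(\psi-C_1u-\varepsilon)_+$ vanishes near~$B$, so it is
$L^*$-subharmonic on $M$ by Lemma~\ref{lem:kato}.  Outside $B$,
equation \eqref{eq:first} gives
\[
  \psi\leqslant(Cu)^{2/3}\leqslant\varepsilon+C_\varepsilon u .
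\]
Hence $\psi'\leqslant C_\varepsilon u$.  The maximum principle on
$\Omega_j$ then gives $\psi'\leqslant C_\varepsilon(u-u_j)$, which
tends to zero.  This proves the claim.

The one-form $V=\theta+d\log u$ thus satisfies $dV=F$ and
$|V|^2\leqslant C_1^3u$.  For a Lipschitz function $\chi$ with compact
support, anti-self-duality gives
\[
  \int\chi^2|F|^2=-\int\chi^2F\wedge F=2\int\chi\,d\chi\wedge V\wedge F,
\]
and so
\begin{equation}
  \label{eq:stokes}
  \int\chi^2|F|^2\leqslant C\int u\,|d\chi|^2 .
\end{equation}

It remains to choose~$\chi$.  Let $w_j$ solve $Lw_j=-\sigma$ on
$\Omega_j$ with zero boundary values.  By adjointness these increase to
a finite positive function $w$ with $\int w\sigma=\int u\sigma$.  For
small $\varepsilon>0$, let $\eta(t)$ be $0$ for
$t\leqslant\varepsilon^2$, be $1$ for $t\geqslant\varepsilon$, and be
affine in $\log t$ in between.  Put
\[
  \phi(t)=\int_0^\infty\min(t,\tau)\,\eta'(\tau)^2\,d\tau .
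\]
Then $\phi(0)=0$, $\phi'\geqslant0$, $\phi''=-(\eta')^2$ and
$\phi\leqslant1/|\log\varepsilon|$.  Green's formula for $u$ and $w_j$
gives $\int_{\partial\Omega_j}u|dw_j|=\int(w-w_j)\sigma$.  Green's
formula for $u$ and $\phi(w_j)$ then reads
\[
  \int u\,\eta'(w_j)^2|dw_j|^2+\int u\,\phi'(w_j)\sigma
  =\int\phi(w_j)\sigma+\phi'(0)\int(w-w_j)\sigma .
\]
Take $\chi=\eta(w_j)$ in \eqref{eq:stokes} and let $j\to\infty$.  We
obtain $\int\eta(w)^2|F|^2\leqslant C/|\log\varepsilon|$.  Letting
$\varepsilon\to0$ gives $F=0$, and proves Theorem~\ref{thm:closed}.

\section{The metric completion}
\label{sec:completion}

In this section and the next, we assume that $g$ is complete and that
$\theta=d\log H$ with $H$ non-constant.  All norms, distances, volumes
and operators now refer to the hyperKähler metric $g_0=g/H$.  Let $N$
be its metric completion, put $S=N\setminus M$, and extend the volume
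measure by zero on the closed set~$S$.

Completeness of $g$ enters through cut-off functions.  With $\rho$ the
$g$-distance from a point $x_0\in M$, put
$\chi_k=\min(1,(2-\rho/k)_+)$.  These functions have compact support
in~$M$, increase to~$1$, and satisfy
\begin{equation}
  \label{eq:cutoff}
  |d\chi_k|^2\leqslant H/k^2 .
\end{equation}

Let $P_t$ and $\vec P_t$ be the heat semigroups of the Friedrichs
extensions of $\nabla^*\nabla$ on functions and on one-forms of~$M$.
Write $p_t$ and $\vec p_t$ for their kernels.  On any Riemannian
manifold $|\vec P_t\gamma|\leqslant P_t|\gamma|$, see~\cite{Guneysu}.
As $P_t$ is the minimal heat semigroup, $P_t\phi\le\phi$ for each
non-negative superharmonic~$\phi$.  This applies to $H$
and~$\sqrt H$.

\begin{lemma}
  \label{lem:commute}
  For $f\in W^{1,2}_0(M)$, we have $dP_tf=\vec P_t\,df$.
\end{lemma}

\begin{proof}
  It is enough to prove the corresponding statement for resolvents,
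  with $f\in C_c^\infty(M)$.  Let $v=(\lambda-\Delta)^{-1}f$, and let
  $v_j$ be the Dirichlet solutions on~$\Omega_j$.  These are bounded by
  $\sup|f|/\lambda$.  As $H$ is harmonic,
  \[
    \int H|dv_j|^2+\lambda\int Hv_j^2=\int Hfv_j ,
  \]
  so $\int H|dv|^2<\infty$.  The form $\gamma=dv$ is in $L^2$ and
  satisfies $(\lambda+\nabla^*\nabla)\gamma=df$, since $\Ric=0$.  Hence
  \[
    \int|\nabla(\chi_k\gamma)|^2+\lambda\int|\chi_k\gamma|^2
    =\int\chi_k^2\,g_0(df,\gamma)+\int|d\chi_k|^2|\gamma|^2 .
  \]
  The last term tends to zero by \eqref{eq:cutoff}.  So $\gamma$ lies
  in $W^{1,2}_0$ and equals $(\lambda+\nabla^*\nabla)^{-1}df$.
\end{proof}

The next result is in the spirit of Honda's work~\cite{Honda} on almost
smooth spaces.

\begin{proposition}
  \label{prop:rcd}
  The space $(N,d,\vol)$ is $\RCD(0,4)$, and $P_t$ is its heat flow.
  The function $H$ is integrable on bounded sets.
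\end{proposition}

\begin{proof}
  Lemma~\ref{lem:commute} gives $|dP_tf|\leqslant P_t|df|$.  In
  particular $|dP_t\chi_k|\leqslant\sqrt H/k$, so $P_t1$ is constant in
  space and hence equal to~$1$.  The maximum principle therefore holds
  for bounded subsolutions of the heat equation.

  Take a non-zero $f\in C_c^\infty(M)$ with
  $0\leqslant f\leqslant\frac12$, and put $v=\delta+P_tf$ for small
  $\delta>0$.  Hamilton's quantity $t|dv|^2/v+v\log v$,
  from~\cite{Hamilton}, is a subsolution that is bounded on finite time
  intervals and is initially negative.  So it remains non-positive.
  This says that $\sqrt{-\log v}$ has Lipschitz constant
  $1/(2\sqrt t)$.  Letting $\delta\to0$, we get
  $P_1f\geqslant C^{-1}\exp(-d(x_0,\cdot)^2)$.  Since
  $\int(1+H)P_1f\leqslant\int(1+H)f$, we conclude that
  \begin{equation}
    \label{eq:gauss}
    \int(1+H)\,e^{-d(x_0,\cdot)^2}<\infty .
  \end{equation}

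  By \eqref{eq:cutoff} and \eqref{eq:gauss}, $d\chi_k\to0$ in $L^2$ on
  bounded sets.  So $S$ has capacity zero, and Lipschitz functions on
  $N$ with bounded support lie in $W_0^{1,2}(M)$.  The Cheeger energy
  of $N$ is thus the quadratic form $\int|df|^2$ on $W_0^{1,2}(M)$.  A
  function with $|df|\leqslant1$ is $1$-Lipschitz for the length metric
  of~$M$, and hence on~$N$.

  For $f\in C_c^\infty(M)$, the function $P_t|df|^2-|dP_tf|^2$ is
  non-negative and vanishes at $t=0$.  Applying $\partial_t-\Delta$ to
  it gives $2|\nabla dP_tf|^2\geqslant\frac12(P_t\Delta f)^2$.
  Minimality of $P_t$ and Jensen's inequality yield
  \[
    |dP_tf|^2+\tfrac t2(\Delta P_tf)^2\leqslant P_t|df|^2,
  \]
  and this extends to $W^{1,2}_0(M)$ by density.  We now have a
  quadratic Cheeger energy, the growth bound \eqref{eq:gauss}, the
  Sobolev-to-Lipschitz property and the Bakry--Ledoux estimate for
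  curvature $0$ and dimension~$4$.  By Erbar, Kuwada and
  Sturm~\cite[Theorem~7]{EKS}, these imply $\RCD(0,4)$.
\end{proof}

We use the following properties of $N$, which are consequences of the
proposition.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} It is proper and geodesic, and satisfies the
  Bishop--Gromov inequality and the Sobolev--Poincaré inequality with
  exponent~$4$ on balls~\cite{Sturm,Rajala}.  For fixed $x$, almost
  every $y$ is joined to $x$ by a unique minimal geodesic
  $\gamma_y\colon[0,1]\to N$ starting at~$x$.  The image of $\vol$ under
  $y\mapsto\gamma_y(t)$ is at most $t^{-4}\vol$, see~\cite{GRS}.
\item\label{R2} The heat kernel is continuous, has two-sided Gaussian
  bounds, and satisfies
  \[
    t^2p_t(x,z)\geqslant s^2p_s(y,z)\,e^{-d(x,y)^2/4(t-s)}
    \qquad(0<s<t),
  \]
  see~\cite{Jiang,JLZ}.
\item\label{R3} As $M$ is dense, Bishop--Gromov gives
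  $C^{-1}r^4\leqslant\vol B(p,r)\leqslant\frac12\pi^2r^4$ for small
  $r$, with $C$ uniform on bounded sets.  So $\vol$ is the Hausdorff
  measure and $N$ is non-collapsed.  The density
  $\Theta(p)=\lim_{r\to0}\vol B(p,r)/(\frac12\pi^2r^4)$ lies in
  $(0,1]$, and tangent cones are metric cones~\cite{DPG}.  Convergence
  of heat kernels~\cite{AHT} gives
  $(4\pi t)^2p_t(p,p)\to1/\Theta(p)$ as $t\to0$.
\item\label{R4} For each $\delta>0$ there is an $\varepsilon>0$ with
  the following property~\cite{DPG,BNS}.  If $\Theta(p)>1-\varepsilon$,
  then for all small $r$ there is a harmonic map
  $u\colon B(p,2r)\to\bR^4$ for which the averages of
  $|g_0(du_i,du_j)-\delta_{ij}|$ and $r^2|\nabla du_i|^2$ are at
  most~$\delta^2$.
\end{enumerate}
Since $H$ is positive, harmonic and non-constant, $M$ is non-parabolic.
Let $G=\int_0^\infty p_t\,dt$ be its Green's function.  By~\ref{R2},
$G(x_0,\cdot)$ has a positive lower bound on each bounded set.

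\begin{lemma}
  \label{lem:small}
  \leavevmode
  \begin{enumerate}
  \item For $x\in M$ and almost every $y$, the minimal geodesic from
    $x$ to $y$ lies in~$M$.
  \item If $\phi\geqslant0$ is continuous and superharmonic on $M$, and
    $B\subset N$ is a ball, then
    $\vol(\{\phi>\lambda\}\cap B)\leqslant C\lambda^{-2}$ for all
    $\lambda>0$.  In particular $H\in L^{3/2}(B)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The function $H$ is bounded near $x$ and integrable on bounded sets.
  By~\ref{R1}, it is integrable along $\gamma_y$ for almost every~$y$.
  If such a geodesic met $S$, then its initial segment would be a
  divergent curve in $M$ of finite $g$-length.  This proves~(i).

  Non-parabolicity and~\ref{R1} give
  $\|\zeta\|_{L^4(B)}^2\leqslant C\int|d\zeta|^2$ for
  $\zeta\in C_c^\infty(M)$.  So a compact set
  $E\subset\{\phi>\lambda\}\cap B$ in $M$ has
  $\vol(E)^{1/2}\leqslant C\capa(E)$.  The equilibrium potential of $E$
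  is at most $\phi/\lambda$, and its value at $x_0$ is at least
  $\capa(E)\inf_BG(x_0,\cdot)$.  Thus $\capa(E)\leqslant C/\lambda$,
  which gives~(ii).
\end{proof}

\section{Removal of singularities}
\label{sec:removal}

Our aim here is to prove that $N$ is a hyperKähler orbifold.  We first
need integral control of the curvature near~$S$.  This comes from the
regular part of the Green's function,
\[
  m(x)=\int_0^\infty\bigl(p_t(x,x)-(4\pi t)^{-2}\bigr)\,dt,
  \qquad x\in M.
\]
The integrand is non-negative, since $t^2p_t(x,x)$ is non-decreasing
by~\ref{R2}.  The integral converges at $0$ by the local heat
expansion, and at $\infty$ by non-parabolicity.

The following identity is a local form of the index theorem.  The idea
behind it, that on a self-dual background the scalar propagator
determines the spinor one, goes back to~\cite{BCCL}.  We write
$|\Rm|^2=\sum R_{ijkl}^2$.

\begin{proposition}
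  \label{prop:mass}
  On $M$ we have $-\Delta m=|\Rm|^2/(384\pi^2)$.
\end{proposition}

\begin{proof}
  Equation \eqref{eq:box} for $g_0$, whose Lee form is zero, says
  $\sum_AA\,dd^*A^{-1}=\nabla^*\nabla$.  As $\vec P_t$ commutes with
  each~$A$, Lemma~\ref{lem:commute} gives
  \[
    \sum_AA\,dP_td^*A^{-1}=\vec P_t\nabla^*\nabla=-\partial_t\vec P_t
  \]
  on compactly supported one-forms.  The kernel of $dP_td^*$ is
  $d_xd_yp_t(x,y)$.  Taking traces on the diagonal, we get
  $4\tr d_xd_yp_t=-\partial_t\tr\vec p_t$.  Hence
  \begin{equation}
    \label{eq:diagonal}
    \Delta\bigl(p_t(x,x)\bigr)=2\partial_tp_t(x,x)+2\tr d_xd_yp_t
    =2\partial_te_t(x),
  \end{equation}
  where $e_t(x)=p_t(x,x)-\frac14\tr\vec p_t(x,x)$.

  On a Ricci-flat manifold the local heat expansions are~\cite{Gilkey}
  \begin{align*}
    (4\pi t)^2p_t(x,x)&=1+\tfrac1{180}t^2|\Rm|^2+O(t^3),\\
    (4\pi t)^2\tr\vec p_t(x,x)
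    &=4+\bigl(\tfrac4{180}-\tfrac1{12}\bigr)t^2|\Rm|^2+O(t^3).
  \end{align*}
  So $e_t\to|\Rm|^2/(768\pi^2)$ as $t\to0$.  As $t\to\infty$, we have
  $|e_t(x)|\leqslant2p_t(x,x)\to0$ locally uniformly.  Integrating
  \eqref{eq:diagonal} over~$t$ gives the result in the sense of
  distributions.  As $m$ is continuous, it is then smooth.
\end{proof}

As a check on the constant, the Eguchi--Hanson metric has
$m\sim1/(16\pi^2r^2)$, with flux $1/8$, and $\int|\Rm|^2=48\pi^2$.

\begin{corollary}
  \label{cor:mass}
  The curvature is square-integrable on bounded subsets of~$N$.  For
  each $\varepsilon>0$, the set
  $\Sigma_\varepsilon=\{p:\Theta(p)\leqslant1-\varepsilon\}$ has only
  finitely many points in each ball.
\end{corollary}

\begin{proof}
  As $m\geqslant0$ and $G$ is minimal, we have
  $\int G(x_0,\cdot)|\Rm|^2\leqslant384\pi^2m(x_0)$.  This gives the
  first statement.

  Let $p\in\Sigma_\varepsilon$.  By \ref{R2} and \ref{R3},
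  $(4\pi t)^2p_t(p,p)\geqslant1+\varepsilon$ for all~$t$.  Applying
  \ref{R2} in each variable, we get
  $(4\pi t)^2p_t(x,x)\geqslant1+\varepsilon/2$ whenever
  $t\geqslant C_\varepsilon d(x,p)^2$.  Hence
  $m(x)\geqslant c_\varepsilon d(x,p)^{-2}$.  If a ball $B$ contains
  $k$ points of $\Sigma_\varepsilon$, then for large~$\lambda$ the set
  $\{m>\lambda\}\cap B$ has volume at least $kc\lambda^{-2}$, with
  $c>0$ depending only on $B$ and~$\varepsilon$.
  Lemma~\ref{lem:small}(ii), applied to $m$, now bounds~$k$.
\end{proof}

We next run Moser's iteration across~$S$, by a method similar to
Sibner's~\cite{Sibner}.

\begin{lemma}
  \label{lem:moser}
  The curvature is bounded on bounded subsets of~$N$.  Suppose that
  $B=B(p,2r)$ and $r^2|\Rm|\leqslant1$ on $B\cap M$.  Then each closed
  anti-self-dual two-form $\Phi\in L^2(B\cap M)$ satisfies
  \[
    \sup_{B(p,r)\cap M}|\Phi|^2\leqslant\frac C{\vol B}\int_B|\Phi|^2,
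  \]
  with $C$ universal.
\end{lemma}

\begin{proof}
  Let $\Phi$ be either $\Rm=W^-$, on an arbitrary ball~$B$, or a form
  as in the statement.  In both cases $\Phi\in L^2(B)$ and
  $|\nabla^*\nabla\Phi|\leqslant C|\Rm||\Phi|$.  We also have the
  refined Kato inequality
  $|\nabla\Phi|^2\geqslant\frac32|\nabla|\Phi||^2$, see~\cite{CGH}.  So
  for $\delta>0$, the function $f=(|\Phi|^2+\delta)^{1/4}$ lies in
  $L^4(B)$ and satisfies $\Delta f\geqslant-C|\Rm|f$ on $B\cap M$.

  Let $\zeta$ be Lipschitz with compact support in~$B$, and put
  $\phi=\zeta\chi_k$.  For $a\geqslant0$ and $\ell>0$, multiply the
  inequality for $f$ by $\phi^2f^{1/3}\min(f,\ell)^a$ and integrate.
  With $h=f^{2/3}\min(f,\ell)^{a/2}$, the result is
  \begin{equation}
    \label{eq:cacc}
    \int|d(\phi h)|^2
    \leqslant C(1+a)^2\int\bigl(|d\phi|^2+|\Rm|\phi^2\bigr)h^2 .
  \end{equation}
  The integral of $|\Rm|h^2$ over $B$ is finite, by
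  Corollary~\ref{cor:mass}.  By \eqref{eq:cutoff} and
  Lemma~\ref{lem:small}(ii),
  \[
    \int_B|d\chi_k|^2h^2\leqslant
    \ell^ak^{-2}\,\|H\|_{L^{3/2}(B)}\,\|f\|_{L^4(B)}^{4/3}
    \longrightarrow0 .
  \]
  So $\zeta h\in W^{1,2}(N)$, and \eqref{eq:cacc} holds with
  $\phi=\zeta$.

  These inequalities and the Sobolev inequality on $N$ are all that the
  usual iteration needs.  As $|\Rm|\in L^2(B)$, the argument of Brezis
  and Kato~\cite{BK} gives $f\in L^q_{\mathrm{loc}}(B)$ for every
  $q<\infty$.  For $\Phi=\Rm$ this shows that the potential $|\Rm|$
  lies in $L^3_{\mathrm{loc}}(B)$, and Moser's iteration then bounds
  $f$ locally.  In the second case Moser's iteration bounds
  $\sup_{B(p,r)}f^4$ by a universal multiple of the average of~$f^4$,
  and we let $\delta\to0$.
\end{proof}

\begin{theorem}
  \label{thm:orbifold}
  The completion $N$ is a hyperKähler orbifold.
\end{theorem}

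\begin{proof}
  Fix a small $\delta$, with $\varepsilon$ as in~\ref{R4}, and consider
  $p\notin\Sigma_\varepsilon$.  Take $r$ so small that
  $r^2|\Rm|\leqslant1$ on $B(p,2r)\cap M$, and let $u$ be the harmonic
  map of~\ref{R4}.  The forms $d(A\,du_i)$, for $A=I,J,K$, are closed
  and anti-self-dual, and together they determine the trace-free tensor
  $\nabla du_i$.  So Lemma~\ref{lem:moser} gives
  $|\nabla du|\leqslant C\delta/r$ on $B(p,r)\cap M$.

  Let $B'$ be the closed ball of radius $r/3$ about~$p$.  Integrate the
  Hessian bound along the geodesics of Lemma~\ref{lem:small}(i).  We
  find first that the functions $g^{ij}=g_0(du_i,du_j)$ extend to
  Lipschitz functions on $B'$, within $C\delta$ of $\delta_{ij}$.  We
  then get
  \[
    (1-C\delta)\,d(x,y)\leqslant|u(x)-u(y)|\leqslant(1+C\delta)\,d(x,y)
  \]
  for almost all $x,y\in B'$, and hence for all.  So $u$ is
  bi-Lipschitz on $B'$ and is a local diffeomorphism on $B'\cap M$.

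  Let $U\subset\bR^4$ be the open ball of radius $r/4$ about~$u(p)$.
  It misses $u(\partial B')$.  The functions $\chi_k\circ u^{-1}$,
  extended by zero, are therefore locally Lipschitz on~$U$.  Their
  gradients tend to zero in~$L^2$, so their limit is constant almost
  everywhere.  This limit is the indicator function of
  $u(B'\cap M)\cap U$.  As $u(B')$ is closed, it follows that
  $U\subset u(B')$.  Thus $u$ is a chart near~$p$, in which $S$ has
  capacity zero.

  In this chart the coefficients $g^{ij}$ are Lipschitz.  Away from $S$
  they satisfy
  \[
    \Delta g^{ij}=2g_0(\nabla du_i,\nabla du_j),
  \]
  and the right-hand side is quadratic in the first derivatives of the
  metric.  The equation holds weakly across~$S$, so the metric is
  smooth by elliptic regularity.  The parallel tensors $I,J,K$ have
  bounded first derivatives in the chart, and they extend smoothly too.

  Hence $N\setminus\Sigma_\varepsilon$ is a smooth hyperKähler
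  manifold, and $\Sigma_\varepsilon$ is discrete by
  Corollary~\ref{cor:mass}.  Let $p\in\Sigma_\varepsilon$.  By
  Lemma~\ref{lem:small}(i), for small $r$ any two points of
  $B(p,r)\setminus\{p\}$ can be joined in $B(p,3r)\setminus\{p\}$.  So
  the punctured neighbourhood has a single end at~$p$.  It is Einstein,
  has square-integrable curvature, satisfies a Sobolev inequality, and
  has $\vol B(p,r)\leqslant Cr^4$.  Under these conditions Bando, Kasue
  and Nakajima~\cite[Theorem~5.1]{BKN} show that the metric extends
  over $p$ as a smooth orbifold metric.  The parallel tensors $I,J,K$
  extend over the origin of the orbifold chart.
\end{proof}

\section{The conformal factor}
\label{sec:factor}

We start by deciding which potentials give complete metrics.

\begin{proposition}
  \label{prop:complete}
  Let $N$ be a complete hyperKähler four-orbifold, and let $H=c+G\nu$
  be neither identically zero nor identically infinite.  Suppose
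  $S\supset\supp\nu$ is a closed set of measure zero containing the
  singular points.  Then $Hg_0$ is complete on $N\setminus S$ if and
  only if \eqref{eq:wolff} holds at each $p\in S$.  In that case
  $S=\supp\nu$.
\end{proposition}

\begin{proof}
  For $p\in S$, put $\nu_j=\nu(B(p,2^{-j}))$ and
  $A_j=B(p,2^{-j})\setminus B(p,2^{-j-1})$, for $j\geqslant0$.
  Condition \eqref{eq:wolff} at $p$ says that $\sum_j\nu_j^{1/2}$
  diverges.  This can only happen for $p\in\supp\nu$.

  Suppose the sum diverges at each point of~$S$.  We have
  $H\geqslant C^{-1}(1+d(x_0,\cdot))^{-2}$.  So a divergent curve in
  $N\setminus S$ of finite $Hg_0$-length is bounded in $N$ and has
  finite $g_0$-length.  It therefore converges to some $p\in S$.  On
  $A_j$ we have $H\geqslant C^{-1}4^j\nu_j$, so crossing $A_j$ takes
  length at least $C^{-1}\nu_j^{1/2}$.  The curve crosses $A_j$ for all
  large~$j$, which is a contradiction.

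  Conversely, suppose the sum converges at~$p$.  The average of
  $G(\cdot,y)$ over $A_j$ is at most $C\max(2^{-j},d(p,y))^{-2}$ for
  $y$ near~$p$.  So the average of $H$ over $A_j$ is at most
  $C(1+\sum_{i\leqslant j}4^i\nu_i)$.  By the Cauchy--Schwarz
  inequality,
  \[
    \int_{B(p,1)}\frac{\sqrt H}{d(p,\cdot)^3}
    \leqslant C\sum_j2^{-j}\Bigl(1+\sum_{i\leqslant j}2^i\nu_i^{1/2}\Bigr)
    <\infty .
  \]
  Thus $\sqrt H$ is integrable along almost every short radial geodesic
  from~$p$.  Choose one that contains a point outside~$S$, and follow
  it inwards from that point until it first meets~$S$.  This is a
  divergent curve in $N\setminus S$ of finite length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Hopf surfaces are compact, and admissible triples give complete
  metrics by Proposition~\ref{prop:complete}.

  Conversely, let $M$ be complete.  Its Lee form is closed, by
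  Theorem~\ref{thm:closed}.  Suppose first that $\theta=d\log H$.  If
  $H$ is constant, then $M$ is hyperKähler.  Otherwise
  Theorem~\ref{thm:orbifold} gives $M=N\setminus S$ for a complete
  hyperKähler orbifold~$N$, where $S$ is closed, has capacity zero and
  contains the singular points.  The positive harmonic function $H$
  therefore extends to a superharmonic function on~$N$.  In its Riesz
  decomposition the harmonic part is non-negative, and so is constant
  by~\ref{R2}.  Thus $H=c+G\nu$ with $\supp\nu\subset S$.
  Proposition~\ref{prop:complete} shows that $S=\supp\nu$ and that the
  triple is admissible.

  Now suppose that $\theta$ is not exact, and apply the above to the
  universal cover $\widetilde M=N\setminus\supp\nu$.  Some deck
  transformation $\gamma$ satisfies $\gamma^*H=\lambda^{-2}H$ with
  $0<\lambda<1$.  It multiplies $g_0$-distances by~$\lambda$, so it
  extends to a contraction of~$N$ and has a fixed point~$o$.  Then $N$
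  is isometric to its tangent cone $\bH/\Gamma$ at~$o$.  We have
  $G(\gamma x,\gamma y)=\lambda^{-2}G(x,y)$, so uniqueness of the Riesz
  decomposition shows that $c=0$ and that $\nu$ is $\gamma$-invariant.
  As $\nu$ is finite near $o$, it is a point mass at~$o$.  So
  $\widetilde M=(\bH\setminus\{0\})/\Gamma$.  This is simply connected,
  so $\Gamma$ is trivial and $\widetilde M$ is a round cylinder.  Its
  quotient by $\gamma$ is compact, so $M$ is a Hopf surface.
\end{proof}

\section{Hermitian surfaces and circle actions}
\label{sec:consequences}

A Hermitian metric is \emph{pluriclosed} if the torsion of its Bismut
connection is closed.  Those whose Bismut--Ricci form vanishes are the
stationary points of the pluriclosed flow.  The compact surfaces of
this type were determined in~\cite{GI}.

\begin{corollary}
  A complete connected pluriclosed surface with vanishing Bismut--Ricci
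  form is either a compact quotient of a round cylinder
  $\bR\times S^3$, or is globally conformal to a Ricci-flat Kähler
  surface.  In both cases its universal cover is given by an admissible
  triple.
\end{corollary}

\begin{proof}
  On the universal cover the Bismut connection has holonomy in
  $\mathrm{SU}(2)$, so it preserves an almost hyperHermitian structure
  $I,J,K$.  Its torsion is a three-form, so the Nijenhuis tensors are
  totally skew of type $(3,0)+(0,3)$.  In dimension four they therefore
  vanish.  The connection is thus the Bismut connection of each of
  $I,J,K$, and the cover is strong \HKT.  If the Lee form of the
  surface is exact, we have the second alternative.  If not, the last
  paragraph of the proof of Theorem~\ref{thm:main} applies, since it
  only uses that the deck transformations preserve $g$ and~$\theta$.
\end{proof}

Finally, we return to the setting of~\cite{Swann}.

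\begin{corollary}
  Let $M$ be a non-compact complete connected strong \HKT\
  four-manifold with an effective circle action preserving $g,I,J,K$.
  Then the action extends to~$N$, and $\nu$ is a sum of point masses at
  fixed points.  If $N$ is smooth and the action on it is
  tri-Hamiltonian, then
  \[
    g=\Bigl(c+\sum_i\frac{b_i}{\|p-p_i\|}\Bigr)
    \Bigl(\frac1V(dt+\omega)^2+Vg_{\bR^3}\Bigr),
    \qquad V=c'+\frac12\sum_i\frac1{\|p-p_i\|},
  \]
  where $d\omega=-{*_3}dV$, the points $p_i\in\bR^3$ are distinct, and
  the constants $c,c',b_i$ are non-negative.
\end{corollary}

\begin{proof}
  The circle preserves $\theta$, so it scales $H$ by constants.  These
  are equal to~$1$ by compactness.  The action therefore preserves
  $g_0$, extends to $N$ and preserves~$S$.  As $S$ is totally
  disconnected, it is fixed pointwise.  A non-trivial circle in
  $\mathrm{Sp}(1)$ fixes only the origin of~$\bH$, so the fixed points
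  are isolated.  This proves the first statement.

  In the tri-Hamiltonian case, $g_0$ has the stated form
  by~\cite[Theorem~3.1]{Swann}, with one fixed point over each~$p_i$.
  The function $\|p-p_i\|^{-1}$ is positive and $g_0$-harmonic away
  from that point, has a pole there, and has infimum zero.  It is
  therefore a multiple of the Green's function.
\end{proof}

The T-dual of a Gibbons--Hawking metric is $V(dt^2+g_{\bR^3})$, as
in~\cite{GPS}, and its conformal factor has poles along circles.  The
corollary shows that the resulting incompleteness is unavoidable: in a
complete metric with circle symmetry, the poles can lie only at fixed
points.

\end{document}
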